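\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ddbar}{i\partial\bar\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\cF}{\mathcal F}

\title{On singular Chern-Ricci flat metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the singular Chern-Ricci flat metrics of Guedj-Lu dominate a smooth Hermitian metric, and that their metric completions are homeomorphic to the underlying spaces. This holds in every dimension and for arbitrary log terminal singularities, with no K\"ahler assumption. The lower bound is a case of a Schwarz lemma on compact normal complex spaces, in which only the first Chern-Ricci curvature is bounded below.
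\end{abstract}

\maketitle

\section{Introduction}

Calabi-Yau spaces that are both singular and non-K\"ahler occur naturally. They can be obtained by contracting curves on projective threefolds, and they are the intermediate spaces in Reid's proposal \cite{Reid} for connecting Calabi-Yau threefolds. On a compact manifold with vanishing first Bott-Chern class, Tosatti-Weinkove \cite{TW}, following Cherrier \cite{Cher}, showed that any Hermitian metric $\theta$ can be deformed to a Chern-Ricci flat metric $\omega=\theta+\ddbar u$. Guedj-Lu \cite[Theorem E]{GL} extended this to compact spaces $X$ with log terminal singularities, in analogy with the K\"ahler theory of Eyssidieux-Guedj-Zeriahi \cite{EGZ}. The potential $u$ is bounded, and smooth on $X^{\reg}$. The behavior of $\omega$ near the singular set is singled out as an open problem by Di Nezza-Lu \cite[Section 7]{DL}.

We settle the questions of strict positivity, finiteness of the diameter, and the topology of the metric completion. The result holds for pairs, with the terminology recalled in Section~\ref{sec:background}. The Chern-Ricci flat metrics above are solutions with $D=0$ and $\lambda=0$.

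\begin{theorem}\label{thm:main}
Let $(X,D)$ be a compact klt pair, with a Hermitian form $\theta$ and an adapted measure $\mu$. Let $u$ be a bounded smooth function on $M=X^{\reg}\setminus D$ such that
\[ \omega=\theta+\ddbar u>0,\qquad \omega^n=e^{\lambda u}\mu \]
on $M$, for some $\lambda\in\mathbb R$. Then the following hold.
\begin{itemize}
\item[(a)] We have $\omega\geq c\theta$ for some $c>0$. In particular $\omega$ has bounded torsion.
\item[(b)] The identity of $M$ extends to a homeomorphism from $X$ to the metric completion of $(M,\omega)$. In particular $(M,\omega)$ has finite diameter.
\item[(c)] The potential $u$ extends continuously to $X$, and there are $q>1$ and $C>0$ such that $\|f\|_{L^{2q}(\omega)}\leq C\|f\|_{W^{1,2}(\omega)}$ for all $f\in C_c^\infty(M)$.
\end{itemize}
\end{theorem}

Part (a) implies that $\omega$ is asymptotically K\"ahler at every point $x\in X$. Indeed, take a local embedding $z$ centered at $x$, and let $\theta_x$ be obtained by freezing the coefficients of $\theta$ at $x$. Then $\omega_x=\theta_x+\ddbar u$ is closed, and $|\omega-\omega_x|_\omega\leq C|z|$. We do not address finer asymptotics, such as the identification of tangent cones.

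The main work is in part (a), which is a consequence of the following result on arbitrary normal spaces. Throughout, $\Ric(\omega)=-\ddbar\log\omega^n$ is the first Chern-Ricci form.

\begin{theorem}\label{thm:general}
Let $X$ be a compact normal complex space with a Hermitian form $\theta$, and let $Z\supset X^{\sing}$ be a nowhere dense closed analytic subset. Let $u$ be a bounded smooth function on $M=X\setminus Z$ such that $\omega=\theta+\ddbar u>0$. Suppose that on $M$
\begin{enumerate}
\item $\omega^n\geq c\,\theta^n$ for some $c>0$,
\item $\Ric(\omega)\geq-A_0(\omega+\theta)$ for some $A_0\geq1$.
\end{enumerate}
Then $\omega\geq e^{-CA_0(1+\osc u)}\,\theta$, where $C$ depends only on $(X,\theta)$.
\end{theorem}

For K\"ahler $\theta$ these questions are well understood. Strict positivity was proved in several cases by Guedj-Guenancia-Zeriahi \cite{GGZ}, and for metrics with $L^p$ volume density and Ricci curvature bounded below by Chen-Chiu-Hallgren-Sz\'ekelyhidi-T\^o-Tong \cite[Theorem 1.2]{CCHSTT}. The metric completion was identified in special cases by Donaldson-Sun \cite{DS}, Song \cite{Song} and Sz\'ekelyhidi \cite{Sz}, and on all klt K\"ahler spaces by Guo-Song-Sturm \cite{GSS1,GSS2}. In the Hermitian setting Pan \cite{Pan} studied the potentials in families. Guyett-Mc Gowan \cite{GM} identified the limit of Chern-Ricci flat metrics on small resolutions of nodal threefolds, when the form on the singular threefold is K\"ahler. In our results $\theta$ is arbitrary, and $X$ need not be bimeromorphic to a K\"ahler manifold, be smoothable, or have a crepant resolution.

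There are two difficulties when $d\theta\neq0$. First, the usual Chern-Lu inequality involves the second Chern-Ricci curvature (see \cite{Lu,YZ,BS}). Replacing it by the first produces torsion terms that are superlinear in $\tr_\omega\theta$. We show that these terms cancel, up to a linear error, if $\log\tr_\omega\theta$ is replaced by
\[ Q=\log\frac{(\omega+\theta)^n}{\omega^n}. \]
Second, the maximum principle on a resolution only bounds $Q$ up to a logarithmic pole. As in \cite[Proposition 3.1]{CCHSTT} and Guenancia \cite{Gue}, we use the fact that exceptional divisors have no mass against $\omega^{n-1}$. This requires an integration by parts, and so a bound for the torsion, which is itself a consequence of the desired estimate. We therefore work with the penalized equation
\[ \beta^n-\kappa(\beta+\theta)^n=e^{Av}\nu,\qquad \beta=\theta+\ddbar v, \]
whose solutions automatically satisfy $\beta\geq\kappa\theta$. A continuity argument in $A$ then gives a lower bound independent of $\kappa$.

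Section~\ref{sec:background} contains the conventions and the results that we quote. The Chern-Lu inequality is proved in Section~\ref{sec:CL}, and Theorem~\ref{thm:general} in Section~\ref{sec:positive}. In Section~\ref{sec:completion} we deduce Theorem~\ref{thm:main}, using $L^2$ estimates for $\dbar$.

\section{Background}\label{sec:background}

Let $X$ be a compact connected normal complex space of dimension $n\geq2$.

\begin{definition}
A \emph{Hermitian form} on $X$ is a Hermitian metric $\theta$ on $X^{\reg}$ which, near each point of $X$, is the restriction of a smooth Hermitian metric under a local embedding $z:U\hookrightarrow\mathbb C^N$.
\end{definition}

By compactness $|d\theta|_\theta$ and $|\partial\dbar\theta|_\theta$ are bounded. Since curvature decreases in holomorphic subbundles, we also have $\Ric(\theta)\leq C\theta$. For any volume form $\nu$ we write $\Ric(\nu)=-\ddbar\log\nu$, and for a Hermitian metric $\beta$ we write $\Delta_\beta=\tr_\beta\ddbar$.

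Let $\pi:Y\to X$ be a resolution obtained by blowups with centers over $X^{\sing}$. We omit $\pi^*$ from the notation. There is an effective divisor $E$ with support $\pi^{-1}(X^{\sing})$ such that $-E$ is $\pi$-ample. For a suitable metric on $\mathcal O(E)$ and small $b>0$, the function $\rho=b\log|s_E|^2$ satisfies $\rho\leq-1$, and
\[ \omega_Y=\theta+\ddbar\rho \]
extends from $Y\setminus E$ to a Hermitian metric on $Y$ with $\omega_Y\geq\theta/2$. If $X$ is smooth we take $\rho=-1$.

Let $Z$ and $M$ be as in Theorem~\ref{thm:general}. Add to $\rho$ a nonpositive $\omega_Y$-psh function with logarithmic poles along $\pi^{-1}(Z)$ that is smooth elsewhere. This gives $\rho_Z\in C^\infty(M)$ with
\[ \rho_Z\leq-1,\qquad \theta+\ddbar\rho_Z\geq0,\qquad \rho_Z\to-\infty\ \text{ along }Z. \]
A $\theta$-psh function on $M$ that is bounded above extends to a $\theta$-psh function on $Y$. The extension is constant on the fibers of $\pi$, since these are compact and connected.

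Suppose now that $D$ is an effective $\mathbb Q$-divisor and $r(K_X+D)$ is Cartier. A local generator $\sigma$ defines a volume form $\mu_0=(i^{rn^2}\sigma\wedge\bar\sigma)^{1/r}$, with $\Ric(\mu_0)=0$ on $X^{\reg}\setminus D$. An \emph{adapted measure} $\mu$ is locally a smooth positive multiple of $\mu_0$, see \cite{EGZ}. On a log resolution $\mu$ is comparable to $\prod|s_i|^{2a_i}dV$, where the $s_i$ define the components of a simple normal crossing divisor. The pair is \emph{klt} if all $a_i>-1$. On $X^{\reg}\setminus D$ we have
\begin{equation}\label{eq:adapted}
\Ric(\mu)\geq-C\theta,\qquad \mu\geq c\,\theta^n.
\end{equation}
The second inequality holds because, by normality, the functions $(dz_{i_1}\wedge\dots\wedge dz_{i_n})^{\otimes r}/\sigma$ are holomorphic.

The following two results are used in Section~\ref{sec:completion}.

\begin{theorem}[See {\cite[Theorem B]{GL}}]\label{thm:GL}
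Let $Y'\to X$ be a resolution and let $0\leq f\in L^p(Y')$ be nonzero, with $p>1$. Then there are $c>0$ and a bounded $\theta$-psh function $w$ on $Y'$ with $(\theta+\ddbar w)^n=cf\,dV$.
\end{theorem}

\begin{theorem}[See {\cite[Section 3]{Dem00}}]\label{thm:twisted}
Let $V$ admit a complete K\"ahler metric, and let $\mu_0$ be a volume form on $V$ with $\Ric(\mu_0)=0$. Let $\Phi$ be smooth, and let $\tau_1,\tau_2$ be smooth, positive and bounded. Suppose that
\[ \Theta=\tau_1\ddbar\Phi-\ddbar\tau_1-\tau_2^{-1}i\partial\tau_1\wedge\dbar\tau_1>0. \]
Let $\alpha$ be a $\dbar$-closed $(0,1)$-form whose norms with respect to $\Theta$ and to some K\"ahler metric are in $L^2(e^{-\Phi}\mu_0)$. Then there is a function $v$ with $\dbar v=\alpha$ and
\[ \int_V\frac{|v|^2}{\tau_1+\tau_2}\,e^{-\Phi}\mu_0\leq2\int_V|\alpha|_\Theta^2\,e^{-\Phi}\mu_0. \]
\end{theorem}

Here functions are viewed as $(n,0)$-forms with values in $K_V^{-1}$, equipped with the metric $e^{-\Phi}\mu_0$.

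Finally we need cutoff functions. Fix a smooth $\eta_0:\mathbb R\to[0,1]$ that vanishes on $(-\infty,-2]$ and equals $1$ on $[-1,\infty)$. Fix also a smooth convex function $\gamma$ that is constant on $(-\infty,-3]$, with $\gamma(s)=s$ for $s\geq-1/2$ and $\gamma''>0$ on $[-2,-1]$.

\begin{lemma}\label{lem:cutoff}
Let $v,\phi$ be bounded smooth $\theta$-psh functions on $M$. Put $\beta=\theta+\ddbar v$ and $g=v-\phi$. As $t\to\infty$ we have the following.
\begin{itemize}
\item[(a)] With $D_t=M\cap\{-2t\leq\rho\leq-t\}$,
\[ \int_{D_t}\big(\omega_Y+t^{-1}i\partial\rho\wedge\dbar\rho+t\,i\partial g\wedge\dbar g+t\beta\big)\wedge\beta^{n-1}\to0. \]
\item[(b)] The functions $\eta_t=\eta_0(\rho_Z/t)\in C_c^\infty(M)$ satisfy $\int_M i\partial\eta_t\wedge\dbar\eta_t\wedge\beta^{n-1}\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
It is enough to work over compact subsets of an open set $U\subset X$ with an embedding $z$. For large $C$ the functions $\varphi_1=v+C|z|^2+C$ and $\varphi_2=\phi+C|z|^2+C$ are nonnegative, bounded and psh on $\pi^{-1}(U)$. Let $T=(\ddbar\varphi_1)^{n-1}$. On $M\cap U$ we have
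\[ \beta\leq\ddbar\varphi_1,\qquad i\partial g\wedge\dbar g\leq\ddbar(\varphi_1^2+\varphi_2^2). \]
We use the standard properties of Monge-Amp\`ere products in \cite[Chapter III]{Dem}. By the Chern-Levine-Nirenberg inequalities, quasi-psh functions are locally integrable for $\omega_Y\wedge T$, and for $\ddbar\varphi\wedge T$ whenever $\varphi$ is bounded and psh. Since $t\leq-\rho$ on $D_t$, the first, third and fourth terms in (a) tend to zero.

For the second term, the smooth functions $\rho_t=t\gamma(\rho/t)$ decrease to $\rho$, so weakly
\[ \ddbar\rho_t\wedge T\to(\omega_Y-\theta)\wedge T+2\pi b\,[E]\wedge T. \]
The measure $[E]\wedge T=(\ddbar\varphi_1|_E)^{n-1}$ vanishes. Indeed, it does not charge nowhere dense analytic subsets of $E$. On a Zariski dense open subset of $E$, the function $\varphi_1$ is locally pulled back from a manifold of dimension at most $\dim X^{\sing}\leq n-2$. Now
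\[ \ddbar\rho_t=\gamma'(\rho/t)(\omega_Y-\theta)+t^{-1}\gamma''(\rho/t)\,i\partial\rho\wedge\dbar\rho, \]
and $T$ does not charge $E$. Hence the positive measures $t^{-1}\gamma''(\rho/t)\,i\partial\rho\wedge\dbar\rho\wedge T$ tend weakly to zero. This proves (a).

In the same way, $t^{-1}\gamma''(\rho_Z/t)\,i\partial\rho_Z\wedge\dbar\rho_Z\wedge T$ is at most $\big(\theta+\ddbar(t\gamma(\rho_Z/t))\big)\wedge T$. The latter has locally uniformly bounded mass, because $|t\gamma(\rho_Z/t)|\leq|\rho_Z|$. So the integral in (b) is $O(1/t)$.
\end{proof}

\section{A Chern-Lu inequality with the first Chern-Ricci curvature}\label{sec:CL}

The results of this section are local. For a Hermitian metric $g$ and vector fields $\xi,\eta$ that are constant in holomorphic coordinates, write
\[ R^g(\xi,\eta)=-\partial_\xi\partial_{\bar\xi}g_{\eta\bar\eta}+|\partial_\xi g_{\eta\,\bar\cdot}|_g^2 \]
for the bisectional curvature of the Chern connection. This is not symmetric in $\xi,\eta$. Its trace over $\eta$ is the first Chern-Ricci curvature. We say that a semipositive $(1,1)$-form is \emph{of class $K$} if it is locally $f^*h$, where $f$ is holomorphic and $h$ is a Hermitian metric whose curvature and torsion satisfy
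\[ 2R^h(\xi,\eta)-R^h(\eta,\xi)+2|T^h(\xi,\eta)|^2\leq K|\xi|^2|\eta|^2. \]
The forms $\theta$ and $\omega_Y$ are of class $K$ for some $K>0$.

\begin{proposition}\label{prop:CL}
Let $\alpha=\sum_jc_j\alpha_j$ be a finite sum, where the $\alpha_j$ are of class $K$ and the $c_j>0$ are constants. Let $\beta$ be a Hermitian metric with $d\beta=d\alpha$. Put $\tilde\beta=\beta+\alpha$, and
\[ Q=\log\frac{\tilde\beta^n}{\beta^n},\qquad W(\sigma)=\tr_\beta\sigma-\tr_{\tilde\beta}\sigma \]
for $(1,1)$-forms $\sigma$. Then
\[ \Delta_\beta Q\geq W\Big(\Ric(\beta)-n^2K\sum_j\alpha_j\Big). \]
\end{proposition}

\begin{proof}
Locally $\alpha=f^*h$, where $f=(f_j)$ and $h=\bigoplus c_jh_j$. Also $\beta=\alpha+\ddbar\phi$ and $\tilde\beta=2\alpha+\ddbar\phi$ for a function $\phi$. For constant vector fields $\xi,\eta,\zeta$, consider the holomorphic sections $s_\xi=df(\xi)$, and so on, of the pulled back tangent bundle with its Chern connection. Put $P=\nabla_\xi s_\eta$ and $P'=\nabla_\eta s_\xi$, so that $P-P'=T^h(s_\xi,s_\eta)$. We have
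\[ \partial_\xi\alpha_{\eta\bar\zeta}=\langle P,s_\zeta\rangle,\qquad \partial_\xi\partial_{\bar\xi}\alpha_{\eta\bar\eta}=|P|^2-R^h(s_\xi,s_\eta), \]
and similarly with $\xi,\eta$ exchanged. The derivatives of $\phi$ cancel in the following differences:
\begin{align*}
\partial_\xi\partial_{\bar\xi}\tilde\beta_{\eta\bar\eta}-\partial_\eta\partial_{\bar\eta}\beta_{\xi\bar\xi}&=2|P|^2-|P'|^2-2R^h(s_\xi,s_\eta)+R^h(s_\eta,s_\xi),\\
\partial_\xi\tilde\beta_{\eta\bar\zeta}-\partial_\eta\beta_{\xi\bar\zeta}&=\langle2P-P',s_\zeta\rangle.
\end{align*}
Since $|\zeta|_{\tilde\beta}^2=|\zeta|_\beta^2+|s_\zeta|^2$, the second identity and the Cauchy-Schwarz inequality give
\[ |\partial_\xi\tilde\beta_{\eta\,\bar\cdot}|^2_{\tilde\beta}\leq|\partial_\eta\beta_{\xi\,\bar\cdot}|_\beta^2+|2P-P'|^2. \]
Using $|2P-P'|^2-2|P|^2+|P'|^2=2|P-P'|^2$, we obtain
\begin{equation}\label{eq:bisec}
\begin{aligned}
R^{\tilde\beta}(\xi,\eta)-R^\beta(\eta,\xi)&\leq2R^h(s_\xi,s_\eta)-R^h(s_\eta,s_\xi)+2|T^h(s_\xi,s_\eta)|^2\\
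&\leq K\sum_jc_j|\xi|_{\alpha_j}^2|\eta|_{\alpha_j}^2.
\end{aligned}
\end{equation}

At a point, choose a $\beta$-unitary frame $e_i$ in which $\alpha$ is diagonal, with eigenvalues $x_i\geq0$. Then $W(\sigma)=\sum_i\frac{x_i}{1+x_i}\sigma_{i\bar i}$. We trace \eqref{eq:bisec} over $\xi$ with $\beta$, and over $\eta$ with $\tilde\beta$. Only first Chern-Ricci forms appear:
\[ \tr_\beta\Ric(\tilde\beta)-\tr_{\tilde\beta}\Ric(\beta)\leq K\sum_jc_j\sum_{i,k}\frac{|e_i|^2_{\alpha_j}|e_k|^2_{\alpha_j}}{1+x_i}. \]
The left side is $W(\Ric(\beta))-\Delta_\beta Q$. To bound the right side, fix $j$ and put $t_i=c_j|e_i|^2_{\alpha_j}\leq x_i$. Suppose that $t_1$ is the largest of these. Then
\[ \frac{t_i}{1+x_i}\leq\frac{t_i}{1+t_i}\leq\frac{t_1}{1+t_1}\leq\frac{x_1}{1+x_1}. \]
So the $j$-th term is at most $n^2Kc_j^{-1}\frac{x_1}{1+x_1}t_1\leq n^2KW(\alpha_j)$.
\end{proof}

Assume now that $\alpha>0$. For $\kappa\geq0$ define
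\[ \cF_\alpha(\beta)=\beta^n-\kappa(\beta+\alpha)^n=(1-y)\beta^n,\qquad y=\kappa e^Q. \]
This operator is of the same kind as the twisted $J$-operator in \cite{Chen}. We call $\beta>0$ \emph{admissible} if $y<1$. In terms of the eigenvalues $\lambda_i=1/x_i$ of $\beta$ relative to $\alpha$ we have $Q=\sum\log(1+1/\lambda_i)$. So $Q$ and $y$ are convex and decreasing in $\beta$. Hence the admissible set is convex, and $\log\cF_\alpha$ is concave and increasing on it. The linearization of $\log\cF_\alpha$ is $(1-y)^{-1}L$, where
\[ L(\sigma)=\tr_\beta\sigma-y\tr_{\tilde\beta}\sigma=(1-y)\tr_\beta\sigma+yW(\sigma). \]
For a function $f$ we write $Lf=L(\ddbar f)$. The quantity that we will estimate is
\[ \Psi=Q-\log(1-y)=\log\frac{(\beta+\alpha)^n}{\cF_\alpha(\beta)}. \]
We will often use that $0\leq W(\sigma)\leq L(\sigma)\leq\tr_\beta\sigma$ for $\sigma\geq0$, and that
\begin{equation}\label{eq:elementary}
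W(\alpha)\geq\tr_\beta\alpha-n,\qquad 0\leq Q\leq\Psi,\qquad \beta\geq e^{-Q}\alpha.
\end{equation}
Since $Q\leq\tr_\beta\alpha$, for any $N>0$ we also have
\begin{equation}\label{eq:threshold}
\tr_\beta\alpha\leq N\ \text{ and }\ \kappa\leq\tfrac12e^{-N}\quad\Longrightarrow\quad\Psi\leq N+1.
\end{equation}

\begin{corollary}\label{cor:CL}
Suppose that $\beta=\alpha+\ddbar v>0$ satisfies $\cF_\alpha(\beta)=e^{Av}\nu$, for a volume form $\nu$ and $A\geq0$. Then
\[ L\Psi\geq W\Big(\Ric(\nu)+A\alpha-n^2K\sum_j\alpha_j\Big)-nA. \]
\end{corollary}

\begin{proof}
Let $\chi=-\log(1-y)$ and $\sigma=y(1-y)^{-2}i\partial Q\wedge\dbar Q\geq0$. Then
\[ \ddbar\chi=\frac y{1-y}\ddbar Q+\sigma,\qquad \ddbar\Psi=\frac1{1-y}\ddbar Q+\sigma. \]
As $L(\sigma)\geq W(\sigma)$, this gives $L\Psi\geq\Delta_\beta Q+W(\ddbar\chi)$. The equation says that $\beta^n=e^{Av+\chi}\nu$, so
\[ \Ric(\beta)+\ddbar\chi=\Ric(\nu)+A\alpha-A\beta. \]
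Now apply Proposition~\ref{prop:CL}, and use $W(\beta)\leq n$.
\end{proof}

\section{Strict positivity through a penalized equation}\label{sec:positive}

The goal of this section is Theorem~\ref{thm:general}. We normalize $\sup u=0$, and define $\nu$ and $G$ on $M$ by
\[ \nu=e^{-A_0u}\omega^n=e^{-G}\theta^n. \]
The hypotheses imply that $\Ric(\nu)\geq-2A_0\theta$, and that $G$ is bounded above. Since $\ddbar G=\Ric(\nu)-\Ric(\theta)\geq-C\theta$, the function $G$ extends to a quasi-psh function on $Y$. For $A\geq1$ and $0<\kappa\leq\kappa_0=\frac12e^{-9n}$, we consider the equation
\begin{equation}\label{eq:pen}
\beta=\theta+\ddbar v>0,\qquad \cF_\theta(\beta)=e^{Av}\nu\quad\text{on }M.
\end{equation}
Note that $u$ solves it when $A=A_0$ and $\kappa=0$.

\begin{proposition}\label{prop:exist}
Equation \eqref{eq:pen} has a bounded solution $v_A\in C^\infty(M)$ for which $\Psi\leq-C\rho$. The constant may depend on $A$ and $\kappa$.
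\end{proposition}

In the proof we regularize $G$ and the Jacobian of $\pi$ separately, as in \cite{CCHSTT}, and we use $\rho$ as a barrier, as in Tsuji \cite{Tsuji}.

\begin{proof}
\emph{Step 1: smooth data.} By \cite{BK} there are smooth functions $\hat G_j\searrow G$ on $Y$ with $\ddbar\hat G_j\geq-C\omega_Y$. For $\epsilon=1/j\leq1/8$, let $G_\epsilon$ be a regularized maximum of $G+\epsilon\rho_Z$ and $\hat G_j-1$, equal to the maximum where the two differ by at least $1/4$. Then $G_\epsilon$ is smooth on $Y$, and satisfies $G_\epsilon\geq G-1$ and $\ddbar G_\epsilon\geq-C\omega_Y$. By Dini's theorem, $G_\epsilon=G+\epsilon\rho_Z$ on any given compact subset of $M$ once $\epsilon$ is small.

The function $J=\theta^n/\omega_Y^n$ is locally the squared norm of the holomorphic section $\Lambda^nd\pi$ of a Hermitian vector bundle, and it vanishes only on $E$. So for $0<\sigma_\epsilon\leq\epsilon$, the function $\psi_\epsilon=\log(J+\sigma_\epsilon)$ satisfies
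\[ \ddbar\psi_\epsilon\geq-C\omega_Y,\qquad C\rho\leq\psi_\epsilon\leq C. \]
Choose $\sigma_\epsilon$ so that $\sigma_\epsilon e^{-G_\epsilon}\leq\epsilon^n$, and put $\nu_\epsilon=e^{\psi_\epsilon-G_\epsilon}\omega_Y^n$. Then $\nu_\epsilon\to\nu$ locally smoothly on $M$, and
\begin{equation}\label{eq:nueps}
\nu_\epsilon\leq e\nu+\epsilon^n\omega_Y^n,\qquad \Ric(\nu_\epsilon)\geq-\ddbar\psi_\epsilon-C\omega_Y.
\end{equation}
All of these constants are independent of $\epsilon$.

\emph{Step 2: the equation on $Y$.} Let $\alpha=(1-\epsilon)\theta+\epsilon\omega_Y$, so that $0<\alpha\leq2\omega_Y$. We claim that
\begin{equation}\label{eq:peneps}
\beta=\alpha+\ddbar v>0,\qquad\cF_\alpha(\beta)=e^{Av}\nu_\epsilon
\end{equation}
has a smooth solution on $Y$. We use the continuity method, replacing $\nu_\epsilon$ by $\nu_\epsilon^s\,\cF_\alpha(\alpha)^{1-s}$ for $s\in[0,1]$. In this step constants may depend on $\epsilon$. At $s=0$ the solution is $v=0$. Openness holds since $(1-y)^{-1}L-A$ is invertible. At a maximum of $v$ we have $\beta\leq\alpha$, and at a minimum $\beta\geq\alpha$, so $|v|\leq C$. Corollary~\ref{cor:CL} gives
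\[ L(\Psi-Bv)\geq(B-C)L(\alpha)-n(A+B). \]
Take $B=\max(2C,A)$. At a maximum of $\Psi-Bv$ we get $L(\alpha)\leq4n$, and so $\Psi\leq5n+1$ by \eqref{eq:elementary} and \eqref{eq:threshold}. Thus $\Psi\leq C$ on $Y$.

This bounds $(\beta+\alpha)^n$ from above and $1-y\geq e^{-\Psi}$ from below, while the equation bounds $\beta^n$ from below. So $\beta$ stays in a compact subset of the admissible set, where the equation is concave and uniformly elliptic. The Evans-Krylov theorem, in the form given in \cite{TWWY}, and the Schauder estimates bound all derivatives of $v$. This proves the claim.

\emph{Step 3: uniform bounds for $v$.} From now on constants are independent of $\epsilon$. Let $\omega_1$ be a Gauduchon metric on $Y$, so that $\int\beta\wedge\omega_1^{n-1}=\int\alpha\wedge\omega_1^{n-1}\leq C$. On a fixed ball in $M$ we have $\beta^n\geq ce^{Av}\omega_1^n$. By the arithmetic-geometric mean inequality and Jensen's inequality, the average of $v$ on this ball is bounded above. As $v$ is $2\omega_Y$-psh, it follows that $\sup v\leq C$.

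For the lower bound let $\underline v=u/2+\delta\rho_Z\leq0$, where $0<\delta\leq1/8$. Then
\[ \underline\beta=\alpha+\ddbar\underline v\geq\tfrac12\omega+\tfrac14\alpha. \]
Since $5^n\kappa\leq1/2$, this and \eqref{eq:nueps} give $\cF_\alpha(\underline\beta)\geq\frac12\underline\beta^n\geq c\nu_\epsilon$. The function $v-\underline v$ has a minimum in $M$. At that point $\beta\geq\underline\beta$, so $e^{Av}\geq c$. Hence $v\geq\underline v+A^{-1}\log c$ on $M$. Letting $\delta\to0$ we get $v\geq-C$.

\emph{Step 4: the logarithmic bound.} On $Y\setminus E$ consider
\[ H=\Psi+\psi_\epsilon+B\big((1-\epsilon)\rho-v\big), \]
and note that $\ddbar((1-\epsilon)\rho-v)=\omega_Y-\beta$. We apply Corollary~\ref{cor:CL} with $\alpha_1=\theta$ and $\alpha_2=\omega_Y$. Using \eqref{eq:nueps} and $(L-W)(\ddbar\psi_\epsilon+C\omega_Y)\geq0$, we find that
\[ LH\geq(B-C)L(\omega_Y)-n(A+B). \]
Take $B=\max(2C,A)$. Since $H\to-\infty$ along $E$, it attains a maximum. At that point $L(\omega_Y)\leq4n$, so $\tr_\beta\alpha\leq9n$ and $\Psi\leq9n+1$. Therefore $H\leq C$, and $\Psi\leq-C\rho$.

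As in Step 2, this bounds all derivatives of $v$ on compact subsets of $M$. A subsequential limit as $\epsilon\to0$ is the required solution.
\end{proof}

\begin{lemma}\label{lem:compare}
Let $0\leq\kappa\leq\kappa_0$. Let $v,v'$ be bounded and smooth on $M$, with $\beta=\theta+\ddbar v$ and $\beta'=\theta+\ddbar v'$ admissible. If $\cF_\theta(\beta)\leq e^{Av}\nu$ and $\cF_\theta(\beta')\geq e^{Av'-s}\nu$ for a constant $s$, then $v'\leq v+s/A$.
\end{lemma}

\begin{proof}
For $0<\delta<1$, the function $(1-\delta)v'+\frac\delta2\rho_Z-v$ has a maximum in $M$. At that point $\beta\geq(1-\delta)\beta'+\delta\theta/2$. By the convexity of $y$, and since $y(\theta/2)=3^n\kappa\leq1$, we get $1-y(\beta)\geq(1-\delta)(1-y(\beta'))$. So $\cF_\theta(\beta)\geq(1-\delta)^{n+1}\cF_\theta(\beta')$ there, and the maximum is at most $s/A+O(\delta)$. Let $\delta\to0$.
\end{proof}

\begin{lemma}\label{lem:C0}
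There is a constant $C$, independent of $\kappa$ and of $A,A'\geq1$, such that
\[ \|v_A\|_\infty\leq C\,\frac{1+\log A}A,\qquad\|v_A-v_{A'}\|_\infty\leq C|A-A'|. \]
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:compare} three times. Since $\cF_\theta(\theta)\leq e^G\nu$, comparison with a constant gives $v_A\leq A^{-1}\sup G$. Next let $v'=u/(2A)\leq0$. Then $\beta'\geq\omega/(2A)+\theta/2$, so $\cF_\theta(\beta')\geq cA^{-n}e^{Av'}\nu$. This gives the lower bound for $v_A$. Finally, $v_{A'}$ solves the equation with parameter $A$ up to the factor $e^{(A'-A)v_{A'}}$, which gives the second estimate.
\end{proof}

Let $\theta$ be of class $K$. For the rest of the section we fix
\[ B=n^2K+2A_0+1,\qquad N_0=n(B+2), \]
and we denote by $\Psi_A$ the function $\Psi$ associated to $v_A$. By Lemma~\ref{lem:C0} there is a constant $C_*$ such that $N_0+1+B\osc v_A\leq C_*$ for all $A$ and $\kappa$. We put $N_1=\max\{N_0,\,n+(n+1)e^{C_*}\}$, and from now on we assume that
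\[ 0<\kappa\leq\min\{\kappa_0,\tfrac12e^{-N_1}\}. \]

\begin{lemma}\label{lem:apriori}
For $0<\delta\leq1$, the function $H_\delta=\Psi_A-Bv_A+\delta\rho_Z$ satisfies $LH_\delta>0$ wherever $\tr_\beta\theta>N_0$. If $\Psi_A$ is bounded, then
\[ \Psi_A\leq N_0+1+B\osc v_A\leq C_*. \]
\end{lemma}

\begin{proof}
Corollary~\ref{cor:CL} gives $L\Psi_A\geq(A-B+1)W(\theta)-nA$. We also have
\[ L(-Bv_A+\delta\rho_Z)\geq(B-1)L(\theta)-nB. \]
So $LH_\delta\geq AW(\theta)-n(A+B)$. This is positive if $\tr_\beta\theta>N_0$, since then $W(\theta)>n(B+1)$. If $\Psi_A$ is bounded, then $H_\delta$ has a maximum in $M$, and $\Psi_A\leq N_0+1$ at that point by \eqref{eq:threshold}. Let $\delta\to0$.
\end{proof}

It remains to remove the logarithmic pole allowed by Proposition~\ref{prop:exist}. We can do this whenever $v_A$ is uniformly close to the potential of a strictly positive current.

\begin{proposition}\label{prop:removal}
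There is an $\epsilon_0>0$, depending only on $\kappa$ and $\theta$, with the following property. Suppose that $\phi\in C^\infty(M)$ satisfies
\[ \theta+\ddbar\phi\geq e^{-C_*}\theta,\qquad\osc(v_A-\phi)\leq\epsilon_0. \]
Then $\Psi_A$ is bounded.
\end{proposition}

\begin{proof}
We first estimate the adjoint of $L$. Let $S=\beta^{n-1}-\kappa(\beta+\theta)^{n-1}$, so that $L(\sigma)\beta^n=n\,\sigma\wedge S$. The formal adjoint of $L$ with respect to $\beta^n$ is
\[ L^*f=\frac{n\,\ddbar(fS)}{\beta^n}=Lf+V(f)+c_0f,\qquad V(f)=\frac{2n\operatorname{Re}(i\partial f\wedge\dbar S)}{\beta^n}. \]
Write $|\nabla f|_L^2=L(i\partial f\wedge\dbar f)$. We claim that
\begin{equation}\label{eq:adjoint}
|c_0|\leq\Lambda,\qquad|V(f)|\leq\Lambda|\nabla f|_L,
\end{equation}
with $\Lambda$ depending only on $\kappa$ and $\theta$. Use a $\beta$-unitary frame in which $\theta$ is diagonal, with eigenvalues $x_i$. Since $y<1$ we have $1+x_i\leq\kappa^{-1}$. Together with $d\beta=d\theta$ and the bounds for $|d\theta|_\theta$ and $|\partial\dbar\theta|_\theta$, this bounds $c_0$. Next,
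\[ \dbar S=(n-1)\,\dbar\theta\wedge\big(\beta^{n-2}-2\kappa(\beta+\theta)^{n-2}\big), \]
and the last factor is diagonal and bounded. So $V(f)$ is a sum of bounded multiples of the terms $f_k\,\dbar\theta(e_i,\bar e_k,\bar e_i)$ and their conjugates. Each of these is at most $C|f_k|\,x_k^{1/2}x_i$ in absolute value. The claim follows, because $\sum x_k|f_k|^2\leq\kappa^{-1}W(i\partial f\wedge\dbar f)\leq\kappa^{-1}|\nabla f|_L^2$.

Next we construct a positive supersolution of $L^*$ on $\Omega=\{\tr_\beta\theta>N_1\}$. After adding a constant to $\phi$, the function $g=v_A-\phi$ takes values in $[0,\epsilon_0]$. On $\Omega$ we have
\[ Lg\leq n-e^{-C_*}L(\theta)\leq n-e^{-C_*}(N_1-n)\leq-1. \]
Let $m=\epsilon_0+g-g^2/(4\epsilon_0)$, so that $\epsilon_0\leq m\leq2\epsilon_0$. By \eqref{eq:adjoint}, on $\Omega$
\[ L^*m\leq-\frac12-\frac{|\nabla g|_L^2}{2\epsilon_0}+\Lambda|\nabla g|_L+2\epsilon_0\Lambda\leq-\frac12+\epsilon_0\Big(\frac{\Lambda^2}2+2\Lambda\Big). \]
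We choose $\epsilon_0$ so that the right side is nonpositive.

Let $h_0=N_1+1+B\|v_A\|_\infty$. By \eqref{eq:threshold} we have $\{H_\delta\geq h_0\}\subset\Omega$. Let $\chi$ be a smooth convex function that vanishes on $(-\infty,0]$, with $0<\chi'\leq1$ on $(0,\infty)$. Put $P=\chi(H_\delta-h_0)$. Then $0\leq P\leq\Psi_A\leq-C\rho$. By Lemma~\ref{lem:apriori} we have $LP\geq0$, with strict inequality where $H_\delta>h_0$.

Let $\eta=\eta_0(\rho/t)$. On the support of $\eta$ the function $\Psi_A$ is bounded, so there $H_\delta\to-\infty$ along $Z$. The supports of $\eta$ and $P$ therefore meet in a compact subset of $M$, and we can integrate by parts. Using $P\,L^*m\leq0$, we get
\begin{align*}
\int_M\eta m\,LP\,\beta^n&=\int_MP\,L^*(\eta m)\,\beta^n\\
&\leq Ct\int_{D_t}\Big(|L\eta|+|\nabla\eta|_L\big(1+|\nabla g|_L\big)\Big)\beta^n\\
&\leq C\int_{D_t}\Big(\tr_\beta\omega_Y+t^{-1}|\partial\rho|_\beta^2+t|\partial g|_\beta^2+t\Big)\beta^n.
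\end{align*}
In the last line we used $-\omega_Y\leq\ddbar\rho\leq\omega_Y$. By Lemma~\ref{lem:cutoff}(a) this tends to zero as $t\to\infty$. Hence $LP=0$ on $M$, and so $H_\delta\leq h_0$. Letting $\delta\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Fix $\kappa$ as above. By Lemma~\ref{lem:C0} there are $A_0<A_1<\dots<A_l$ such that $\osc v_{A_l}\leq\epsilon_0$ and $\osc(v_{A_j}-v_{A_{j+1}})\leq\epsilon_0$ for $0\le j<l$. Proposition~\ref{prop:removal}, with $\phi=0$, shows that $\Psi_{A_l}$ is bounded.

Suppose that $\Psi_{A_{j+1}}$ is bounded. Then it is at most $C_*$ by Lemma~\ref{lem:apriori}, so $\theta+\ddbar v_{A_{j+1}}\geq e^{-C_*}\theta$ by \eqref{eq:elementary}. Proposition~\ref{prop:removal}, with $\phi=v_{A_{j+1}}$, shows that $\Psi_{A_j}$ is bounded. By induction $\Psi_{A_0}$ is bounded. So $v=v_{A_0}$ satisfies
\begin{equation}\label{eq:final}
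\theta+\ddbar v\geq e^{-(N_0+1+B\osc v)}\,\theta,
\end{equation}
and $y\leq\kappa e^{C_*}$. In particular
\[ e^{A_0v}\nu\leq(\theta+\ddbar v)^n\leq(1-\kappa e^{C_*})^{-1}e^{A_0v}\nu. \]
Since $\omega^n=e^{A_0u}\nu$, Lemma~\ref{lem:compare} for the unpenalized operator shows that $v\to u$ uniformly as $\kappa\to0$. The inequality \eqref{eq:final} passes to the limit. This proves the theorem, because $B,N_0\leq CA_0$ with $C$ depending only on $n$ and $K$.
\end{proof}

\section{The metric completion}\label{sec:completion}

We now prove Theorem~\ref{thm:main}, taking $Z=X^{\sing}\cup\operatorname{Supp}D$. We have $\Ric(\omega)=\Ric(\mu)-\lambda(\omega-\theta)$, so by \eqref{eq:adapted} Theorem~\ref{thm:general} applies. Thus $\omega\geq c\theta$, and $|d\omega|_\omega=|d\theta|_\omega$ is bounded. This is part (a).

Let $d$ be the length distance of $(M,\omega)$, and let $B(p,r)\subset M$ be its balls. By (a), smooth functions on $X$ are Lipschitz for $d$. Fix $x\in X$, and a closed embedding $z$ of a neighborhood of $x$ into the ball of radius $2$, with $z(x)=0$. We assume that $r(K_X+D)$ is trivial there, so that $\mu_0$ is defined. Put $U=\{|z|<1\}$ and $U^\circ=U\cap M$. By (a), for large $C_1$ the function $\varphi=u+C_1|z|^2$ defines a K\"ahler metric $\omega'=\ddbar\varphi$ on $U^\circ$ with
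\[ \omega\leq\omega'\leq C\omega. \]
The measures $\omega'^n,\omega^n,\mu,\mu_0$ are all comparable on $U^\circ$. By \eqref{eq:adapted} and normality, a holomorphic function in $L^2(U^\circ,\mu_0)$ extends holomorphically to $U$.

The Sobolev inequality comes from an auxiliary Monge-Amp\`ere equation, a method developed in the K\"ahler case by Guo-Phong-Song-Sturm \cite{GPSS}.

\begin{proposition}\label{prop:Sobolev}
There are $q>1$ and $C,\ell>0$ such that the following hold.
\begin{itemize}
\item[(a)] For $f\in C_c^\infty(U^\circ)$ we have $\|f\|_{L^{2q}(\omega')}\leq C\|\nabla f\|_{L^2(\omega')}$.
\item[(b)] If $r\leq1\leq k$, $B(p,r)\subset\{|z|<1/2\}$ and $f\in\mathcal O(U)$, then
\[ |f(p)|^2e^{-k\varphi(p)}\leq C(k/r^2)^\ell\int_{B(p,r)}|f|^2e^{-k\varphi}\mu_0. \]
\end{itemize}
\end{proposition}

\begin{proof}
On a log resolution write $\mu=f_0\,dV$. By the klt condition $f_0\in L^{2s-1}$ for some $s>1$. Put $a=1/(2ns)$. For nonempty open sets $\Omega\Subset U^\circ$, the functions $f_\Omega=\mu(\Omega)^{-na}\mathbf 1_\Omega f_0$ are uniformly bounded in $L^s$, by the Cauchy-Schwarz inequality. We claim that the first Dirichlet eigenvalue for $\omega'$ satisfies
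\begin{equation}\label{eq:FK}
\lambda_1(\Omega)\geq c\,\mu(\Omega)^{-a}.
\end{equation}
Otherwise there are $\Omega_j$ with $\lambda_1(\Omega_j)\leq4^{-j}\mu(\Omega_j)^{-a}$. Apply Theorem~\ref{thm:GL} to $\sum2^{-j}f_{\Omega_j}$, and add $C|z|^2$ to the solution. We obtain a bounded psh function $w$ on $U^\circ$ with $(\ddbar w)^n\geq c2^{-j}\mu(\Omega_j)^{-na}\omega'^n$ on $\Omega_j$. The inequality for mixed Monge-Amp\`ere measures \cite{Dinew} gives $\Delta_{\omega'}w\geq c2^{-j/n}\mu(\Omega_j)^{-a}$ on $\Omega_j$. For real $f\in C_c^\infty(\Omega_j)$, integration by parts and the Cauchy-Schwarz inequality give
\[ \int f^2e^w\Delta_{\omega'}w\;\omega'^n\leq\int e^w|\partial f|^2_{\omega'}\,\omega'^n. \]
So $\lambda_1(\Omega_j)\geq c2^{-j/n}\mu(\Omega_j)^{-a}$, which is a contradiction for large $j$. The Faber-Krahn inequality \eqref{eq:FK} implies (a) with $q=1/(1-a)$, see \cite{BCLS}.

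For (b), the function $F=|f|^2e^{-k\varphi}$ is bounded on $B(p,r)$ and satisfies $\Delta_{\omega'}F\geq-nkF$. We apply Moser iteration, using (a) and cutoff functions of $d(p,\cdot)$. To give these compact support we multiply them by the functions $\eta_t$ of Lemma~\ref{lem:cutoff}(b). Since $F$ is bounded, the resulting errors vanish as $t\to\infty$.
\end{proof}

A partition of unity on $X$ now gives the Sobolev inequality in Theorem~\ref{thm:main}(c).

For the remaining statements we can assume that $x\in Z$. Let $Y'\to X$ be a log resolution of $(X,D)$ and of the maximal ideal of $x$, obtained by blowups over $Z$. Let $E_i=\{s_i=0\}$ be the components of the preimage of $Z$. The psh extension of $\varphi$ is constant on the fiber over $x$, and we normalize this constant to be zero. By upper semicontinuity
\begin{equation}\label{eq:usc}
\limsup_{p\to x}\varphi(p)\leq0.
\end{equation}

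We choose a weight by the usual tie-breaking argument from birational geometry. Over $U$ the measure $\mu_0$ is comparable to $\prod|s_i|^{2a_i}dV$, and $\log|z|^2=\sum d_i\log|s_i|^2+O(1)$. Here $d_i>0$ exactly when $E_i$ lies over $x$. There are metrics on the $\mathcal O(E_i)$, and arbitrarily small $b_i>0$, such that $\theta+\ddbar\sum b_i\log|s_i|^2$ extends to a Hermitian metric on $Y'$. This is an open condition on the $b_i$. So we can assume that $a_i-b_i>-1$ for all $i$, and that
\[ c_x=\min_{d_i>0}\frac{1+a_i-b_i}{d_i} \]
is attained at a single index, say $i=0$. For suitable $C_2,C_3$ the function
\[ \psi=c_x\log|z|^2+\sum b_i\log|s_i|^2+C_2|z|^2-C_3 \]
is smooth and psh on $U^\circ$, is at most $-1$, and tends to $-\infty$ along $Z$. Moreover
\begin{equation}\label{eq:plt}
e^{-\psi}\mu_0\ \text{ is comparable to }\ |s_0|^{-2}\prod_{i\neq0}|s_i|^{2a_i'}dV,\qquad a_i'>-1.
\end{equation}

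Put $\hat\varphi=-\log(-\psi)-\log(1-|z|^2)$. The exhaustion function $\log(-\psi)-\log(1-|z|^2)$ of $U^\circ$ has bounded gradient for $\ddbar\hat\varphi$. So $\ddbar\hat\varphi$ is a complete K\"ahler metric on $U^\circ$.

The next lemma is an Ohsawa-Takegoshi extension from the singular point $x$.

\begin{lemma}\label{lem:OT}
There is a constant $C$ such that for every $k\geq1$ there is $f_k\in\mathcal O(U)$ with $f_k(x)=1$ and $\int_U|f_k|^2e^{-k\varphi}\mu_0\leq C$.
\end{lemma}

\begin{proof}
For $t\geq2$ put $\psi_t=t\gamma(\psi/t)$. This is bounded and psh, with $\psi\leq\psi_t\leq-1$. We apply Theorem~\ref{thm:twisted} on $U^\circ$ with
\[ \Phi=k\varphi+\psi,\qquad\tau_1=-\psi_t+\log(-\psi_t),\qquad\tau_2=(1-\psi_t)^2, \]
and $\alpha=\dbar\zeta_t$, where $\zeta_t=1-\gamma'(\psi/t)$. A direct computation gives
\[ \Theta=\tau_1\ddbar\Phi+(1-\psi_t^{-1})\,\ddbar\psi_t>t^{-1}\gamma''(\psi/t)\,i\partial\psi\wedge\dbar\psi. \]
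So $|\alpha|_\Theta^2\leq t^{-1}\gamma''(\psi/t)$. Since $\tau_1+\tau_2\leq Ce^{-\psi}$, the solution of $\dbar v=\alpha$ satisfies
\[ \int_U|v|^2e^{-k\varphi}\mu_0\leq CI_t,\qquad I_t=\frac1t\int_{\{\psi\geq-3t\}}e^{-k\varphi-\psi}\mu_0. \]
For fixed $t$ the function $\tau_1+\tau_2$ is bounded, so we also have $\int|v|^2e^{-\psi}\mu_0<\infty$. The function $f=\zeta_t-v$ is holomorphic on $U$, and $v=1-f$ near $x$. By \eqref{eq:plt}, $e^{-\psi}\mu_0$ is not integrable near $x$. Hence $f(x)=1$.

As $t\to\infty$ we have $\int\zeta_t^2e^{-k\varphi}\mu_0\to0$. It remains to bound $\limsup I_t$ independently of $k$. By \eqref{eq:plt} only a neighborhood of $E_0$ contributes. Cover $E_0$ by finitely many polydiscs with coordinates $(w_0,w')$ adapted to the $E_i$, such that $E_0=\{w_0=0\}$. On $\{\psi\geq-3t\}$ we have $|w_0|\geq e^{-Ct}$. So each polydisc contributes at most
\[ \frac Ct\int_{e^{-Ct}}^1J_k(s)\,\frac{ds}s,\qquad J_k(s)=\iint e^{-k\varphi(se^{i\vartheta},w')}\prod_{i\neq0}|w_i|^{2a_i'}\,d\vartheta\,dV(w'). \]
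For each $w'$, the function $\varphi(\cdot,w')$ is subharmonic and vanishes at the origin. By upper semicontinuity and the mean value inequality, it tends to zero in $L^1(d\vartheta)$ as $s\to0$. Since $\varphi$ is bounded, dominated convergence shows that $\lim_{s\to0}J_k(s)$ is finite and independent of $k$. We take $f_k=f$ for sufficiently large $t$.
\end{proof}

We also need a weighted estimate of Agmon type, of the kind used by Delin \cite{Delin} for the decay of Bergman kernels.

\begin{lemma}\label{lem:Agmon}
Let $w$ be a bounded, real, locally Lipschitz function on $U^\circ$ with $|\dbar w|^2_{\omega'}\leq k$. Let $\alpha$ be a $\dbar$-closed $(0,1)$-form with $|\alpha|_{\omega'}$ bounded. Then there is a function $v$ with $\dbar v=\alpha$ and
\[ \int_U|v|^2e^{w-k\varphi}\mu_0\leq\frac4k\int_U|\alpha|_{\omega'}^2e^{w-k\varphi}\mu_0. \]
\end{lemma}

\begin{proof}
For $0<\epsilon\leq1$ put $\Phi=k\varphi+\epsilon\hat\varphi$. Equip $U^\circ$ with the complete metric $\ddbar\Phi\geq k\omega'$, and $K^{-1}$ with the metric $e^{-\Phi}\mu_0$. For $K^{-1}$-valued $(n,1)$-forms $\sigma$ in the domains of $\dbar$ and $\dbar^*$, the Bochner-Kodaira inequality gives $\|\sigma\|^2\leq\|\dbar\sigma\|^2+\|\dbar^*\sigma\|^2$.

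Let $\dbar_w=e^{w/2}\dbar e^{-w/2}=\dbar-\frac12\dbar w\wedge$. Since $|\dbar w|\leq1$ in our metric, the operator $(\dbar_w,\dbar_w^*)$ differs from $(\dbar,\dbar^*)$ by an operator of norm at most $1/2$. Thus
\[ \|\sigma\|^2\leq4\big(\|\dbar_w\sigma\|^2+\|\dbar_w^*\sigma\|^2\big). \]
By the usual duality argument we can solve $\dbar_w(e^{w/2}v)=e^{w/2}\alpha$ with $\|e^{w/2}v\|^2\leq4\|e^{w/2}\alpha\|^2$. This gives the required estimate with $\Phi$ in place of $k\varphi$. As $e^{-\epsilon\hat\varphi}\leq-\psi\in L^1(\mu_0)$, we can take a weak limit as $\epsilon\to0$.
\end{proof}

\begin{proposition}\label{prop:point}
If $p_j,q_j\in M$ both converge to $x$ in $X$, then $d(p_j,q_j)\to0$. Moreover $\varphi(p_j)\to0$.
\end{proposition}

\begin{proof}
Since $z$ is Lipschitz for $d$, there is an $r_0\in(0,1]$ such that $B(p,3r_0)\subset\{|z|<1/2\}$ for all $p$ near $x$. We apply Proposition~\ref{prop:Sobolev}(b) to the functions $f_k$ of Lemma~\ref{lem:OT}, and get
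\[ \limsup_{j\to\infty}e^{-k\varphi(p_j)}\leq C(k/r_0^2)^\ell. \]
Letting $k\to\infty$ and using \eqref{eq:usc}, we find that $\varphi(p_j)\to0$. The same holds for $q_j$.

Suppose that along a subsequence $d(p_j,q_j)\geq5r$, where $0<r\leq r_0$. Let $\zeta_j$ be a Lipschitz cutoff function equal to $1$ on $B(p_j,2r)$ and to $0$ outside $B(p_j,3r)$, with $|\dbar\zeta_j|_{\omega'}\leq1/r$. Let
\[ w_j=\sqrt k\,\min\big\{r,\ \operatorname{dist}\big(d(p_j,\cdot),[2r,3r]\big)\big\}. \]
Then $|\dbar w_j|^2_{\omega'}\leq k$. Also $w_j=0$ on the support of $\dbar\zeta_j$, and $w_j=r\sqrt k$ on $B(p_j,r)\cup B(q_j,r)$. By Lemma~\ref{lem:Agmon} there is $v_j$ with $\dbar v_j=f_k\dbar\zeta_j$ and
\[ \int_U|v_j|^2e^{w_j-k\varphi}\mu_0\leq\frac C{kr^2}. \]
The function $g_j=\zeta_jf_k-v_j$ is holomorphic on $U$. We have $v_j=f_k-g_j$ on $B(p_j,r)$, and $v_j=-g_j$ on $B(q_j,r)$. So Proposition~\ref{prop:Sobolev}(b) gives
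\[ \limsup_{j\to\infty}\Big(|1-g_j(p_j)|^2+|g_j(q_j)|^2\Big)\leq C(k/r^2)^\ell\,\frac{e^{-r\sqrt k}}{kr^2}. \]
Fix $k$ so large that the right side is less than $1/16$. Then $|g_j(p_j)-g_j(q_j)|\geq1/2$ for large $j$.

On the other hand, the $g_j$ are bounded in $L^2(U,\mu_0)$. By the closed graph theorem they are bounded in the Fr\'echet space $\mathcal O(U)$, so by Montel's theorem they are equicontinuous at $x$. Since $p_j,q_j\to x$, this is a contradiction.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
The second statement of Proposition~\ref{prop:point} shows that $u$ has a limit at each point of $Z$. So $u$ extends continuously, which finishes (c).

Let $\hat X$ be the completion of $(M,d)$. By the first statement, the sequences in $M$ that converge to a given $x\in X$ are Cauchy, and they have a common limit $\iota(x)\in\hat X$. A diagonal argument shows that $\iota:X\to\hat X$ is continuous. Its image is compact and dense, so $\iota$ is surjective. It is injective because smooth functions on $X$ separate points and are Lipschitz for $d$. As $X$ is compact, $\iota$ is a homeomorphism. This proves (b).
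\end{proof}

\end{document}
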